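\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\cq}{\chi^{(0)}_{top}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Witten--Veneziano Relation and Mass Gap\\ for the Massive Schwinger Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Witten--Veneziano relation is exact in the Schwinger model with massless
fermions. We extend it to every fermion mass $m$, for the bosonized continuum
theory in infinite volume at $\theta=0$. Let $\mu$ be the meson mass which the
relation predicts from the topological susceptibility $\cq$ of the pure gauge
theory. We prove that the vacuum is unique and that the mass gap $M$ obeys
$M\ge 2m$ and $|M-\mu|\le Km$, where $K$ is a numerical constant. In
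particular $M$ exceeds a fixed multiple of $\mu$ for all $m$. For the
susceptibility of the full theory we prove
$1/\chi_{top}\le 1/\cq+2\pi/(3m^2)$.
\end{abstract}

The Witten--Veneziano relation (WVR) \cite{Wit,Ven} expresses the mass of the
singlet pseudoscalar meson $\eta'$ through the topological susceptibility
$\cq$ of the gauge theory without fermions. In the Schwinger model (SM) with
charge $e$ one has $\cq=e^2/4\pi^2$ and a decay constant with $|f_1|^2=1/\pi$.
The predicted mass $\mu$ is therefore given by
\begin{equation}
\mu^2=\frac{4}{|f_1|^2}\,\cq=\frac{e^2}{\pi}. \label{wv}
\end{equation}
For massless fermions this is exact. Seiler and Stamatescu \cite{SS} obtained
it with a contact term in place of $\cq$, and Gattringer and Seiler \cite{GS}
treated several flavours. Azakov, Joos and Wipf \cite{AJW} computed $\cq$ on
the torus and on the circle and showed that it tends to the contact term in
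infinite volume. The later discussions \cite{GRTV,Sei} also concern the chiral
limit.

With a fermion mass $m>0$ the model is no longer soluble. The meson mass and
the susceptibility have been studied in mass perturbation theory
\cite{Gat,Adam}. Fr\"ohlich and Seiler \cite{FS} proved a mass gap for small
$m/e$ in the presence of a Thirring interaction. The exponential clustering
proved by Gubinelli and Meyer \cite{GM} covers the SM itself, again for small
$m/e$. For arbitrary $m/e$, Bauerschmidt and Webb \cite{BW} constructed the
infinite volume limit with the inequalities of Fr\"ohlich and Park \cite{FP},
and they proved that the theory with $e=0$ describes free fermions. For $e>0$
they bound the two-point function in momentum space, which does not give a
gap. We know of no earlier proof of a gap for all $m/e$.

In this paper we treat all $e>0$ and $m\ge0$, for one flavour at $\theta=0$.
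The two-point function of the topological charge density $q=eE/2\pi$ will be
seen to have the form
\begin{equation}
\int \la q(x)q(0)\ra\,\ee^{-ipx}\,d^2x
=\cq\Big(1-\mu^2\int\frac{\rho(ds)}{p^2+s}\Big), \label{qq}
\end{equation}
where $\rho$ is a probability measure. Thus the contact term is $\cq$ for
every $m$. The value of (\ref{qq}) at $p=0$ is the susceptibility $\chi_{top}$
of the full theory. We define the lowest mass $M$ and the mean mass $\bar M$
of the $\eta'$ channel by $M^2=\inf\operatorname{supp}\rho$ and
$\bar M^{-2}=\int\rho(ds)/s$, so that
\begin{equation}
M^2\le\bar M^2=\frac{4}{|f_1|^2}\,\frac{\cq}{1-\chi_{top}/\cq}. \label{exact}
\end{equation}
Our result is the following.

\medskip
\noindent
{\it The vacuum is unique, $M$ is the mass gap of the whole theory, and $M$ is
a nondecreasing function of $e$ at fixed $m$. There is a numerical constant
$K$ such that for all $e>0$ and $m\ge0$}
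\begin{gather}
M^2\ge\max\{4m^2,\ \mu^2-Km\mu\}, \label{R1}\\
\bar M^2\ge\mu^2+6m^2, \label{R2}\\
\big|\bar M^2-\mu^2-2\ee^{\gamma}m\mu\big|\le Km^2. \label{R3}
\end{gather}
Here $\gamma$ is Euler's constant. Below, $K$ may change from line to line.

\medskip
Eqs.(\ref{exact}), (\ref{R1}) and (\ref{R3}) imply
\begin{equation}
\Big|M-\frac{2}{|f_1|}\sqrt{\cq}\,\Big|\le Km,\qquad
M^2\ge\frac1K\,\frac{4}{|f_1|^2}\,\cq \label{R4}
\end{equation}
without any restriction on $m/e$. At $m=0$ the first of these is the WVR.
For $m>0$, Eq.(\ref{R2}) is equivalent to
\begin{equation}
\frac1{\chi_{top}}\le\frac1{\cq}+\frac{2\pi}{3m^2}. \label{R5}
\end{equation}
The bounds of \cite{BW} correspond to $\bar M^2\ge\max\{\mu^2,6m^2\}$, which
gives only $\chi_{top}\ge0$ when $6m^2\le\mu^2$. The coefficient $2\ee^\gamma$
in (\ref{R3}) is the known first order of mass perturbation theory
\cite{Adam}; what we add is an error bound valid for all $m$. Some restriction
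on $\theta$ is needed, since at $\theta=\pi$ the gap is found numerically to
close at $m\approx0.33\,e$ \cite{Oku}.

Section 1 defines the model and gives the correlation inequalities. Section 2
treats small $m/e$ and shows that two ultraviolet cutoffs lead to the same
theory for all $m/e$. Section 3 proves (\ref{qq}), (\ref{R2}) and (\ref{R3}).
Section 4 contains the main step, a pointwise comparison with free fermions,
and proves (\ref{R1}).

\section{Euclidean path integral with massive fermions}

As in \cite{FS}, we define the model by its bosonized form \cite{CJS}. The
action is
\[
\int\Big(\tfrac12E^2+\tfrac12(\nabla\phi)^2+i\mu E\phi-2z\cos b\phi\Big)d^2x,
\qquad b=\sqrt{4\pi},
\]
where $z$ is proportional to $m$, and $z\ge0$ at $\theta=0$. The Gaussian
integral over $E$ gives $\phi$ the bare mass $\mu$, and
\begin{equation}
\la E(x)E(y)\ra=\delta(x-y)-\mu^2G_\mu(x-y),\qquad
G_\mu(x-y)=\la\phi(x)\phi(y)\ra. \label{EE}
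\end{equation}
For $m=0$ the field is free, $\rho$ is a point mass at $\mu^2$, and all our
statements are immediate. From now on $m>0$.

Let $\Lambda$ be the disc of radius $L$ about the origin, and let
${\cal N}_C$ denote the centred Gaussian measure with covariance $C$. The
regularized theory is the probability measure
\begin{equation}
d\nu_\mu^{\eps,L}\propto\exp\Big(2z\int_\Lambda\cos b\phi\Big)\,
d{\cal N}_{C_\mu},\qquad
C_\mu=\int_0^\infty\ee^{-\mu^2t}p_t\,dt, \label{nu}
\end{equation}
with two-point function $G_\mu^{\eps,L}$. We use two cutoffs.

For the {\it heat kernel cutoff}, $p_t$ is the kernel of $\ee^{t\Delta}$ if
$t\ge\eps^2$ and is zero otherwise, and $z=\ee^{\gamma/2}m/(4\pi\eps)$.

For the {\it lattice cutoff}, $p_t$ is the heat kernel of the nearest
neighbour Laplacian on $\eps\mathbb Z^2$, and
$z=\sqrt{32}\,\ee^{\gamma}m/(4\pi\eps)$. Lattice functions are regarded as
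step functions on cells centred at the sites. A set is replaced by the cells
whose centres it contains, and distances are measured between centres. A test
function is replaced by its cell averages, which preserves its integral and
its positivity.

Up to $o(1)$, $4\pi C_\mu(0)$ equals $-\gamma-\log(\eps^2\mu^2)$ in the first
case and $\log(32/\eps^2\mu^2)$ in the second. So in both cases $z$ is
independent of $\mu$ and
\begin{equation}
z\,\ee^{-2\pi C_\mu(0)}\to\ee^\gamma m\mu/4\pi\qquad(\eps\to0). \label{zinf}
\end{equation}
We write $x=(x^0,x^1)$, $\phi(f)=\int\phi f$ and
$G(f,g)=\la\phi(f)\phi(g)\ra$. Test functions are real, smooth and compactly
supported, and $f_T$ is the translate of $f$ by $(T,0)$.

We quote three results of \cite{BW} (Theorems 1.7, 1.3 and 1.1 of the arXiv
version). They refer to the heat kernel cutoff.
\begin{itemize}
\item[(A)] For $\mu>0$ the characteristic functional of $\nu_\mu^{\eps,L}$
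converges, as $\eps\to0$ and then $L\to\infty$, to that of a Euclidean
invariant measure. This measure is the massive SM, and $G_\mu$ is its
two-point function.
\item[(B)] Let $\eps\to0$, then $\omega\to0$, then $L\to\infty$. If
$\int f=\int g=0$, then $G^{\eps,L}_\omega(f,g)\to D(f,g)$. Written with a
Feynman parameter, the Fourier transform of $D$ is
\begin{equation}
\hat D(p)=\int_0^1\frac{du}{p^2+m^2/[u(1-u)]}. \label{D}
\end{equation}
\item[(C)] In the same limit, the connected four-point functions of
$\nabla\phi$, smeared with arbitrary test functions, converge to constant
multiples of the current correlations of free Dirac fermions of mass $m$.
These are finite sums of absolutely convergent integrals over closed loops of
four Dirac propagators.
\end{itemize}
By (\ref{D}), $\hat D(p)\le\hat D(0)=1/(6m^2)$ and
$D(f,g_T)=O(\ee^{-2mT})$.

Next we collect the correlation inequalities. Let $C$ be the covariance of the
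Gaussian measure in (\ref{nu}). A shift of the field gives
\begin{equation}
\la\ee^{\phi(f)}\ra=\ee^{(f,Cf)/2}\,\frac{Z(Cf)}{Z(0)},\qquad
Z(\psi)=\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda^n}
\ee^{-U}\,\ee^{ib\sum_j\sigma_j\psi(x_j)}. \label{gas}
\end{equation}
Here $U=2\pi\sum_{i,j}\sigma_i\sigma_jC(x_i-x_j)$, and an integral over $x_j$
includes the sum over the charge $\sigma_j=\pm1$. Since $z\ge0$, we have
$Z(\psi)\le Z(0)$, and hence \cite{FP}
\begin{equation}
\la\ee^{\phi(f)}\ra\le\ee^{(f,Cf)/2},\qquad G(f,f)\le(f,Cf). \label{gauss}
\end{equation}
The argument applies to any covariance $C$. It also shows that the moments
converge in (A).

In the rest of this section we use the lattice cutoff. Let $G_A$ be the
two-point function when the Gaussian measure has covariance $A^{-1}$. We only
need operators $A$ of the form $-\Delta$ plus a constant plus a matrix of
finite support. The measures are then limits of measures on finite boxes, and
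it suffices to argue in a box.

Take two independent copies $\phi,\phi'$ and put
$\phi_\pm=(\phi\pm\phi')/\sqrt2$, as Ginibre did \cite{Gin}. The Gaussian
weight factorizes, and the interaction becomes
\[
\exp\Big(4z\int_\Lambda\cos(b\phi_+/\sqrt2)\cos(b\phi_-/\sqrt2)\Big).
\]
Expanding the exponential shows that $\la F(\phi_+)F(\phi_-)\ra$ is a sum of
squares for every real $F$. For $F(\phi)=\phi(f)\phi(g)-G_A(f,g)$ this
expectation is one half of the joint cumulant of
$\phi(f),\phi(f),\phi(g),\phi(g)$. With a semicolon denoting a covariance, we
obtain
\begin{equation}
\la\phi(f)^2;\phi(g)^2\ra\ge2\,G_A(f,g)^2. \label{rsd}
\end{equation}
For discrete Gaussian measures this inequality is due to Regev and
Stephens-Davidowitz \cite{RSD}.

Let $B\ge0$, write $(\phi,B\phi)=\sum_k\phi(g_k)^2$, and put $G=G_{A+tB}$.
Then (\ref{rsd}) gives
\[
\partial_tG(f,f)=-\tfrac12\sum_k\la\phi(f)^2;\phi(g_k)^2\ra\le-(f,GBGf).
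\]
This says that $\partial_tG^{-1}\ge B$. Therefore, as quadratic forms,
\begin{equation}
G_{A+B}\le(G_A^{-1}+B)^{-1}\le G_A. \label{rpa}
\end{equation}
Take $B=\lambda1_S$, where $S$ is a bounded set or the whole plane. From
$(k,X^{-1}k)=\sup_y[2(k,y)-(y,Xy)]$ with $X=G_A^{-1}+B$ we get
\begin{equation}
G_{A+\lambda1_S}(f+g,f+g)\le G_A(f,f)+\|g\|_2^2/\lambda
\qquad\text{if }\operatorname{supp}g\subset S. \label{split}
\end{equation}

Finally, if $A=-\Delta+\omega^2(x)$, the measure is a ferromagnet with even
single-site distributions. It obeys the Griffiths and FKG inequalities
\cite{GRS}. The former give
\begin{equation}
G_A(x,y)\ge0,\qquad G_A(x,y)\ \text{is nonincreasing in each }\omega^2(u).
\label{grif}
\end{equation}
The latter say that increasing functions of $\phi$ have nonnegative
covariance.

\section{Mass expansion in a finite volume}

The results (A)--(C) hold for one cutoff and (\ref{grif}) for the other, so we
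must show that the two have the same limit. The same estimates will control
small $m/\mu$. The method is that of Brydges and Kennedy \cite{BK}, with the
separate treatment of neutral pairs used in \cite{BK,BB,BW}. For the lattice
limit on a torus see \cite{BH}. We give the details because we need both
cutoffs and an exponential weight.

We choose units with $\mu=1$, assume $\eps\le1$, and allow $m$ to be complex.
Let $0\le\kappa<1$, with $\kappa=0$ on the lattice. Put $\delta=1-\kappa^2$,
$\bar t=\min(t,1)$ and
\[
C^t=\int_0^t\ee^{-s}p_s\,ds,\quad z_t=z\,\ee^{-2\pi C^t(0)},\quad
\tau_t=\int_0^t\ee^{-\delta s}ds,\quad\zeta_t=\max(1,\tau_t^{1/2}).
\]
For both cutoffs, uniformly in $\eps$ and $\kappa$,
\begin{align}
\int\ee^{-s}p_s(x)\,\ee^{\kappa|x^0|}d^2x&\le2\ee^{-\delta s},\label{k1}\\
\int\ee^{-s}|p_s(x+h)-p_s(x)|\,\ee^{\kappa|x^0|}d^2x
&\le K\ee^{-\delta s}|h|\,\bar s^{-1/2}\quad(|h|\le1),\label{k2}\\
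\int p_s(x)\,|x|^{1/2}\ee^{\kappa|x^0|}d^2x&\le Ks^{1/4}\quad(s\le1),
\label{k3}\\
|z_t|\le K|m|\,\bar t^{-1/2}&\le K|m|\,\zeta_t\tau_t^{-1/2}.\label{k4}
\end{align}
In the continuum (\ref{k1})--(\ref{k3}) are Gaussian integrals. On the
lattice, $p_s$ is a product of two symmetric unimodal probability densities,
each with variance $2s$ and maximum at most $Ks^{-1/2}$. This gives
(\ref{k1})--(\ref{k3}), because the total variation of a unimodal density is
twice its maximum. Eq.(\ref{k4}) follows from
$4\pi s\,p_s(0)=1+O(\eps^2/s)$ for $s\ge\eps^2$. By Fourier transformation,
$p_s$ and $C^\infty-C^s$ are, for fixed $s>0$, bounded and Lipschitz uniformly
in $\eps$.

Let $Z_t$ and $U_t$ be defined as in (\ref{gas}) with $C^t$ in place of $C$.
Let $v^t_n$ be the connected parts of the functions $z^n\ee^{-U_t}$. Then, as
a power series in $m$,
\begin{equation}
\log Z_t(\psi)=\sum_{n\ge1}\frac1{n!}\int_{\Lambda^n}v_n^t\,
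\ee^{ib\sum_j\sigma_j\psi(x_j)}. \label{mayer}
\end{equation}
Since $Z_t$ is entire in $m$, this is an identity in any disc where the series
converges. We have $v_1^t=z_t$ and
$v_2^t=z_t^2(\ee^{-4\pi\sigma_1\sigma_2C^t(x_1-x_2)}-1)$. For a set $I$ of at
least two charges, differentiation in $t$ leads to the recursion \cite{BK}
\begin{equation}
v_I^t=-2\pi\int_0^tds\,\ee^{-(U_t-U_s)}
\sum_{\emptyset\ne J\subsetneq I}P_s(J,J')\,v^s_Jv^s_{J'}, \label{rec}
\end{equation}
where $J'=I\setminus J$ and
$P_s(J,J')=\ee^{-s}\sum_{j\in J,\,k\in J'}\sigma_j\sigma_kp_s(x_j-x_k)$.
Note that $U_t\ge U_s$, because the heat kernel is positive definite.

Put $d(I)=\max_{i,j\in I}|x_i^0-x_j^0|$. If $I$ is a pair of opposite charges,
put $r_t(I)=\min(1,|x_1-x_2|\,\bar t^{-1/2})^{1/2}$. In all other cases put
$r_t(I)=1$. We use the norm
\[
\|v_n^t\|=\sup_{x_1,\sigma_1}\int|v_n^t|\,r_t\,\ee^{\kappa d}\,
d^2x_2\cdots d^2x_n,
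\]
with integrals over the whole plane. We claim that there are numerical
constants $K_1,K_2$ with
\begin{equation}
\|v_n^t\|\le n^{n-2}K_2^{n-1}(K_1|m|\zeta_t)^n\,\tau_t^{n/2-1}. \label{tree}
\end{equation}

For $n=1$ this is (\ref{k4}). For two equal charges,
$|v_2^t|\le4\pi|z_t|^2C^t$, which has norm at most $K|m|^2\zeta_t^2$ by
(\ref{k1}) and (\ref{k4}). For two opposite charges, (\ref{rec}) gives
$|v_2^t|\le4\pi\int_0^t|z_s|^2\ee^{-s}p_s\,ds$. By (\ref{k3}) and (\ref{k1})
the norm is then at most
\[
K|m|^2\Big(\int_0^{\bar t}(s/\bar t)^{1/4}\,\frac{ds}{s}+\tau_t\Big)
\le K|m|^2\zeta_t^2.
\]
This fixes $K_1$.

For $n\ge3$, fix the relative positions inside $J$ and inside $J'$, and
integrate over the translations $y$ of $J'$. We have
\begin{equation}
\int|P_s(J,J')|\,\ee^{\kappa d(I)}d^2y\le
K|J||J'|\,\ee^{-\delta s}\,r_s(J)\,r_s(J')\,\ee^{\kappa d(J)+\kappa d(J')}.
\label{join}
\end{equation}
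To see this, note that $d(I)\le d(J)+d(J')+|x_j^0-x_k^0|$ for any $j\in J$ and
$k\in J'$. If $r_s(J)=r_s(J')=1$, use (\ref{k1}). Otherwise let $r_s(J)$, say,
be the smaller of the two. Then $J$ is a neutral pair, and (\ref{k2}) produces
the factor $r_s(J)^2\le r_s(J)r_s(J')$. It follows that
\[
\|v_n^t\|\le K\int_0^td\tau_s\sum_{k=1}^{n-1}\binom nk k(n-k)\,
\|v_k^s\|\,\|v^s_{n-k}\|.
\]
Insert (\ref{tree}) for the lower orders, and use $\zeta_s\le\zeta_t$ and
\[
\sum_{k=1}^{n-1}\binom nk k^{k-1}(n-k)^{n-k-1}=2(n-1)n^{n-2},\qquad
\int_0^t\tau_s^{n/2-2}d\tau_s=\frac{\tau_t^{n/2-1}}{n/2-1}.
\]
Since $2(n-1)/(n/2-1)\le8$, the choice $K_2=8K$ completes the induction.

\medskip
{\it Small fermion mass.} At $t=\infty$, (\ref{tree}) gives
$\|v_n^\infty\|\le n!\,\delta\,(K|m|/\delta)^n$. So the series (\ref{mayer})
converges geometrically for $|m|\le\delta/K_0$, where $K_0$ is a large
numerical constant. Differentiating the logarithm of (\ref{gas}) twice, we
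find
\begin{align}
(C-G^{\eps,L})(f,g)&=4\pi\sum_{n\ge1}\frac1{n!}\int_{\Lambda^n}v_n^\infty
\sum_{i,j}\sigma_i\sigma_j\,Cf(x_i)\,Cg(x_j)\nonumber\\
&=8\pi z_\infty\int_\Lambda Cf\,Cg+{\cal R}(f,g), \label{two}
\end{align}
where $\cal R$ collects the terms with $n\ge2$. Define
\[
N_\kappa(\psi)=\|\ee^{\kappa x^0}\psi\|_2+
\sup_{0<|h|\le1}|h|^{-1/4}\big\|\ee^{\kappa x^0}(\psi(\cdot+h)-\psi)\big\|_2 .
\]
In each term of $\cal R$ insert
$1\le\ee^{\kappa d}\ee^{\kappa x_i^0}\ee^{-\kappa x_j^0}$, and apply the
Schwarz inequality to the integral over common translations. For a neutral
pair the sum over $i,j$ is a product of two differences, and these supply the
factor $r_\infty$. The result is
\[
|{\cal R}(f,g)|\le K|m|^2\delta^{-1}N_\kappa(Cf)\,N_{-\kappa}(Cg).
\]
By Fourier transformation $N_0(Cf)\le K\min(\|f\|_1,\|f\|_2)$. By (\ref{k1}),
$N_{\pm\kappa}(Cf)$ is bounded uniformly in $\eps$ for a test function $f$.
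Moreover $N_{-\kappa}(Cg_T)=\ee^{-\kappa T}N_{-\kappa}(Cg)$.

We now restore $\mu$ and use (\ref{zinf}). For $\mu\ge K_0m$ we obtain
\begin{gather}
0\le(C_\mu-G_\mu^{\eps,L})(f,f)\le K\|f\|_1^2
\quad\text{for both cutoffs and }\eps\le1/\mu,\label{s1}\\
\hat G_\mu(p)=\frac1{p^2+\mu^2}-\frac{2\ee^\gamma m\mu}{(p^2+\mu^2)^2}
+O\Big(\frac{m^2}{\mu^4}\Big),\label{s2}\\
G_\mu(f,g_T)=O\big(\ee^{-T\sqrt{\mu^2-K_0m\mu}}\,\big)
\qquad(T\to\infty).\label{s3}
\end{gather}
The first two come from $\kappa=0$, and the third from $\delta=K_0m/\mu$.

\medskip
{\it Equivalence of the cutoffs.} We return to $\mu=1$ and take $\kappa=0$.
Fix $L$, a test function $f$ and any $m_0>0$. The function $\psi=Cf$ is
bounded and Lipschitz uniformly in $\eps$. Let $v^t_{+-}$ be $v_2^t$ for a
neutral pair, and let $c_t=\int_\Lambda\int_\Lambda v^t_{+-}(x-y)$, which is a
multiple of $m^2$. We shall show that the entire function
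\[
F_\eps(m)=\ee^{-c_\infty}Z_\infty(\psi)
\]
has the same limit for both cutoffs, and that this limit is positive for real
$m$. In this argument constants may depend on $L$, $f$ and $m_0$, but not on
$\eps$.

By (\ref{tree}) we can choose $t\le1$ so small that (\ref{mayer}) converges
for $|m|\le m_0$. For every real function $\psi'$ we then have
\[
|\log Z_t(\psi')-c_t|\le
K+b\int_\Lambda\int_\Lambda|v^t_{+-}(x-y)|\,|\psi'(x)-\psi'(y)|.
\]
Now $Z_\infty(\psi)$ is the average of $Z_t(\psi')$ over a Gaussian field
$\psi'$ with mean $\psi$ and covariance $C^\infty-C^t$. The measure
$r_t|v^t_{+-}|\,d^2x\,d^2y$ has bounded mass on $\Lambda^2$. The Gaussian
variables $(\psi'(x)-\psi'(y))/r_t$ have bounded means and variances. By
Jensen's inequality the double integral has bounded exponential moments.

Furthermore $c_\infty-c_t$ is bounded. Indeed, $U_\infty-U_t\le Kr_t$ for a
neutral pair, so (\ref{rec}) gives
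\[
|v_{+-}^\infty-v_{+-}^t|\le
Kr_t|v^t_{+-}|+4\pi\int_t^\infty|z_s|^2\ee^{-s}p_s\,ds .
\]
Hence $|F_\eps(m)|\le K$ for $|m|\le m_0$. For real $m$ in this disc,
$\log Z_t$ is real, and Jensen's inequality also gives $F_\eps(m)\ge1/K$.

By Vitali's theorem it remains to compare the Taylor coefficients of
$\log F_\eps$. They are integrals over $\Lambda^n$ of $r_\infty v_n^\infty$
times bounded functions; for the neutral pair the factor $r_\infty$ is provided
by $\cos b(\psi(x)-\psi(y))-1$. At distinct points the integrands have the same
limit for both cutoffs, because $z_\infty$, $\psi$ and $C(x)$, $x\ne0$, do. So
we only need to know that $r_tv_n^t$ is uniformly integrable on bounded sets
as $\eps\to0$, for every $0<t\le\infty$.

For one charge or two equal charges this is clear, since $v_n^t$ is bounded. In
the other cases we use (\ref{rec}) and induction on $n$. For fixed $s$, the
kernel $p_s$ is bounded and Lipschitz, so
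$|P_s|\le K_s|J||J'|\,r_s(J)r_s(J')$ by the argument given for (\ref{join}).
The integrand of (\ref{rec}) is thus uniformly integrable at fixed $s$. In the
proof of (\ref{tree}) its norm was bounded by an integrable function of $s$
that does not depend on $\eps$. Dominated convergence in $s$ completes the
induction.

By (\ref{gas}), {\it the two cutoffs give the same limit of
$\la\ee^{\phi(f)}\ra$ as $\eps\to0$, for all $\mu$, $m$ and $L$.} The same
follows for moments and characteristic functionals. In particular (A)--(C)
hold for the lattice cutoff.

\section{Topological susceptibility with massive fermions}

The limiting measure is Euclidean invariant by (A). It is reflection positive
because the lattice measures are, and it obeys (\ref{gauss}). The
Osterwalder--Schrader construction \cite{GJ} gives a Hamiltonian $H$, a vacuum
$\Omega$, and a K\"all\'en--Lehmann representation
\begin{equation}
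\hat G_\mu(p)=\int\frac{\rho(ds)}{p^2+s}\le\frac1{p^2+\mu^2}. \label{KL}
\end{equation}
No subtractions or contact terms occur here, since by (\ref{gauss}) the fields
at sharp time exist and are continuous in time.

Apply (\ref{split}) with $A=-\Delta+\omega^2$, $\lambda=\mu^2-\omega^2>0$ and
$S$ the whole plane. Removing the cutoffs at fixed $\omega$, or in the order
used in (B), gives
\begin{align*}
G_\mu(f+g,f+g)&\le G_\omega(f,f)+\|g\|_2^2/(\mu^2-\omega^2),\\
G_\mu(f+g,f+g)&\le D(f,f)+\|g\|_2^2/\mu^2
\qquad\Big(\int f=0\Big).
\end{align*}
All these forms are bounded on $L^2$, and test functions with zero integral
are dense in $L^2$. So both inequalities hold for all $f,g\in L^2$. Choose
$\hat g=(\mu^2-\omega^2)\hat G_\omega\hat f$ in the first and
$\hat g=\mu^2\hat D\hat f$ in the second. This gives, for $0<\omega<\mu$,
\begin{equation}
\frac1{\hat G_\mu(p)}-\mu^2\ge\frac1{\hat G_\omega(p)}-\omega^2,\qquad
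\frac1{\hat G_\mu(p)}-\mu^2\ge\frac1{\hat D(p)}. \label{mono}
\end{equation}

By (\ref{KL}) the total mass of $\rho$ is at most one. Let
$\mu_1=\max(2\mu,K_0m)$. By (\ref{s1}) the nonnegative function
$(p^2+\mu_1^2)^{-1}-\hat G_{\mu_1}(p)$ is integrable, and by (\ref{mono})
$\hat G_{\mu_1}\le\hat G_\mu$. If the mass of $\rho$ were less than one, that
function would exceed a positive multiple of $1/p^2$ at large $p$, which is
not integrable. So $\rho$ is a probability measure. Eqs.(\ref{EE}) and
(\ref{KL}) now give (\ref{qq}) and (\ref{exact}).

Put $\Pi(\mu)=1/\hat G_\mu(0)-\mu^2=\bar M^2-\mu^2$. The second inequality in
(\ref{mono}) gives $\Pi\ge6m^2$, which is (\ref{R2}). For $\mu\ge K_0m$ and
$K_0$ large enough, (\ref{s2}) gives $\Pi=2\ee^\gamma m\mu+O(m^2)$. For
$\mu<K_0m$, the first inequality in (\ref{mono}) gives
$0\le\Pi(\mu)\le\Pi(K_0m)=O(m^2)$, and $m\mu=O(m^2)$ as well. This proves
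(\ref{R3}).

Since $\cq=\mu^2/4\pi$, Eq.(\ref{exact}) can be written as
\begin{equation}
\frac1{\chi_{top}}=\frac1{\cq}+\frac{4\pi}{\Pi}, \label{LS}
\end{equation}
and (\ref{R5}) follows. For small $m$ we have $\Pi/4\pi=m\Sigma+O(m^2)$, where
$\Sigma=\ee^\gamma\mu/2\pi$ is the condensate of the massless SM. In this
regime (\ref{LS}) has the form known from the effective theory of QCD with
many colours \cite{DV,LSm}.

\section{The infinite volume limit and the mass gap}

We now prove the pointwise bound
\begin{equation}
0\le G_\mu(f,g)\le D(f,g)\qquad\text{for test functions }f,g\ge0.
\label{main}
\end{equation}
Eq.(\ref{grif}) suggests that one simply lower the boson mass to zero. But (B)
requires this to be done at finite $L$, where the constant mode of $\phi$ has
divergent variance. Whether the two limits can be exchanged is left open in
\cite{BW}. We avoid the question by keeping a boson mass on one fixed square.
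This controls the constant mode and preserves the Griffiths inequalities. We
then show that it does not affect averages taken far from the square.

We may assume $\int f=\int g=1$. Given $0<\alpha<1$, choose a test function
$w$ with $\int w=1$ and $\|w\|_2\le\alpha$, and an open square $S$ containing
its support. Let $\lambda=\mu^2/2$ and $\omega^2\le\lambda$. We use the
lattice cutoff, and $\la\cdot\ra$ now refers to $\nu_\omega^{\eps,L}$. Put
\[
\bar\phi=\frac1{|S|}\int_S\phi,\qquad Q=\int_S(\phi-\bar\phi)^2,\qquad
W(y)=\ee^{-\lambda|S|y^2/2},
\]
and for $0\le t\le2\lambda$ define
\[
\la F\ra_t=\frac{\la F\,W(\bar\phi)\,\ee^{-tQ/2}\ra}
{\la W(\bar\phi)\,\ee^{-tQ/2}\ra}.
\]
For $t=\lambda$ this is the ferromagnet with
$A=-\Delta+\omega^2+\lambda1_S$. We call its two-point function $G^S$. Since
$\omega^2+\lambda1_S\le\mu^2$, Eq.(\ref{grif}) gives
\begin{equation}
G_\mu^{\eps,L}(x,y)\le G^S(x,y). \label{cmp}
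\end{equation}
Below, $K_S$ denotes constants that depend only on $S$, $\mu$ and $m$.

\medskip
{\it The constant mode.} Let $F$ be the indicator of an event that depends on
finitely many variables $\phi(h)$ with $\int h=0$. Choose $R$ so that the open
disc of radius $R$ contains the closures of $\Lambda$ and $S$ and the supports
of these $h$. For $\omega<1/R$ let
\[
\ell(x)=\frac{\log(1/\omega|x|)}{\log(1/\omega R)}
\qquad(R\le|x|\le1/\omega),
\]
with $\ell=1$ inside this annulus and $\ell=0$ outside it. Let
$a^2=(\ell,(-\Delta+\omega^2)\ell)$, and let $V$ be the variance of $\bar\phi$
under ${\cal N}_{C_\omega}$. As $\eps\to0$ and then $\omega\to0$,
\begin{equation}
a^2\sim\frac{2\pi}{\log(1/\omega)},\qquad V\sim\frac{\log(1/\omega)}{2\pi}.
\label{aV}
\end{equation}

For $k\in\mathbb Z$ the shift $\phi\to\phi+k\sqrt\pi\,\ell$ leaves $F$ and the
interaction unchanged, because $b\sqrt\pi=2\pi$. It multiplies the Gaussian
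measure by $\exp(kY-\pi k^2a^2/2)$, where $Y$ is linear in $\phi$. We sum over
$k$, pair $k$ with $-k$, and use $\cosh kY\ge1$. This gives
\[
\la F\,W(\bar\phi)\ra\sum_k\ee^{-\pi k^2a^2/2}\le
\Big\la F\sum_kW(\bar\phi+k\sqrt\pi)\Big\ra\le K_S\la F\ra.
\]
By Poisson summation the sum on the left is at least $\sqrt2/a$.

Next apply (\ref{gauss}) to the Gaussian measure weighted by
$\ee^{-y\bar\phi^2/2}$, $y\ge0$. It shows that
$\partial_y\log\la\ee^{-y\bar\phi^2/2}\ra\ge-V/(2+2yV)$, and hence
$\la W(\bar\phi)\ra\ge(1+\lambda|S|V)^{-1/2}$. By (\ref{aV}), $a\to0$ and
$a^2V\to1$. Therefore, for $\omega$ small enough and then $\eps$ small enough,
\begin{equation}
\la F\ra_0\le K_S\,a\,(1+\lambda|S|V)^{1/2}\la F\ra\le K_S\la F\ra.
\label{zero}
\end{equation}

\medskip
{\it The other modes in $S$.} The expectation $\la Q\ra_t$ diverges as
$\eps\to0$, but its variation with $t$ stays bounded. By (\ref{gauss}),
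$\la Q\ra_t\le\Tr QC_\omega$. For a lower bound let again
$\mu_1=\max(2\mu,K_0m)$, so that
$\omega^2\int\phi^2+\lambda|S|\bar\phi^2+tQ\le\mu_1^2\int\phi^2$. Using
(\ref{rpa}), then $0\le Q\le\int_S\phi^2$ and (\ref{s1}), we get
\[
\la Q\ra_t\ge\Tr QG_{\mu_1}^{\eps,L}\ge\Tr QC_{\mu_1}-K|S|.
\]
Let $\hat p^2$ be the symbol of the lattice operator $-\Delta$. On the
Brillouin zone $\hat p^2\ge4p^2/\pi^2$, so uniformly in $\eps$ and $\omega$
\[
\Tr Q(C_\omega-C_{\mu_1})\le\frac1{|S|}\int_S\!d^2x\int_S\!d^2y
\int\frac{d^2p}{(2\pi)^2}\,
\frac{\mu_1^2\,[1-\cos p(x-y)]}{\hat p^2(\hat p^2+\mu_1^2)}\le K_S .
\]
Thus $|\la Q\ra_t-\la Q\ra_{t'}|\le K_S$ for $t,t'\in[0,2\lambda]$. The
Schwarz inequality and (\ref{zero}) now give
\begin{align}
\la F\ra_\lambda^2&\le\la F\ra_0\,
\frac{\la\ee^{-\lambda Q}\ra_0}{\la\ee^{-\lambda Q/2}\ra_0^2}\nonumber\\
&=\la F\ra_0\exp\Big(\frac12\int_0^\lambda
\big(\la Q\ra_t-\la Q\ra_{t+\lambda}\big)dt\Big)\le K_S\la F\ra.
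\label{cont}
\end{align}
The constant does not depend on $F$ or $L$.

\medskip
{\it Averaging over translations.} For test functions $h,h'$ define
\[
\bar G(h,h')=\frac1N\sum_{j=1}^NG^S(h_j,h'_j).
\]
This is a positive symmetric form. Let $\Lim$ denote the upper limit as
$\eps\to0$, $\omega\to0$, $L\to\infty$ and $N\to\infty$, in this order.

Suppose $\int h=0$, and put $X=N^{-1}\sum_{j=1}^N\phi(h_j)^2$. The function
$h$ is the divergence of a smooth compactly supported vector field, so (C)
applies to the variables $\phi(h_j)$. The Dirac propagator is locally
integrable and decays exponentially. By (B) and (C), the limit of
$\la\phi(h_i)^2;\phi(h_j)^2\ra$ therefore depends only on $i-j$ and decays
exponentially. (A general mixing property of this limit is proved in
\cite{BMW}.) After the first three limits, $X$ thus has mean $D(h,h)$ and
variance $O(1/N)$.

Let $F$ be the indicator of $X<D(h,h)-N^{-1/4}$. Chebyshev's inequality gives
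$\Lim\la F\ra=0$, and then (\ref{cont}) gives $\Lim\la F\ra_\lambda=0$. Since
$X\ge0$, the quantity $\bar G(h,h)=\la X\ra_\lambda$ is asymptotically at
least $D(h,h)$. By (\ref{rpa}) it is at most $\la X\ra$, which tends to
$D(h,h)$. By polarization,
\begin{equation}
\Lim|\bar G(h,h')-D(h,h')|=0\qquad\text{if }\int h=\int h'=0. \label{avg}
\end{equation}

To treat $w$, write $w_j=(w_j-w)+w$ and apply (\ref{split}):
\[
G^S(w_j,w_j)\le G_\omega^{\eps,L}(w_j-w,w_j-w)+\alpha^2/\lambda.
\]
By (B) and $\hat D\le1/(6m^2)$,
\begin{equation}
\Lim\bar G(w,w)\le\Big(\frac{2}{3m^2}+\frac2{\mu^2}\Big)\alpha^2. \label{ww}
\end{equation}

Now write $f=(f-w)+w$ and $g=(g-w)+w$. Eqs.(\ref{avg}), (\ref{ww}) and the
Schwarz inequality for $\bar G$ give
\[
\Lim\bar G(f,g)\le D(f-w,g-w)+O(\alpha)=D(f,g)+O(\alpha).
\]
The error terms depend only on $\mu$, $m$, $\|f\|_2$ and $\|g\|_2$, and not on
$S$. On the other hand, (\ref{cmp}) gives
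$\bar G(f,g)\ge N^{-1}\sum_jG_\mu^{\eps,L}(f_j,g_j)$. By (A) the right side
tends to $G_\mu(f,g)$. Letting $\alpha\to0$ proves the upper bound in
(\ref{main}). The lower bound comes from (\ref{grif}).

\medskip
{\it The mass gap.} By (\ref{KL}), $G_\mu$ is a positive superposition of
free propagators, which have positive kernels. For nonzero $f,g\ge0$ this
implies
\[
M=-\lim_{T\to\infty}T^{-1}\log G_\mu(f,g_T).
\]
Eq.(\ref{main}) gives $M\ge2m$. Eq.(\ref{s3}) gives $M^2\ge\mu^2-K_0m\mu$ for
$\mu\ge K_0m$, and for smaller $\mu$ this bound is trivial. This proves
(\ref{R1}). By (\ref{grif}), $M$ is nondecreasing in $\mu$, and hence in $e$.

It remains to exclude lighter states in other channels. We use Simon's
argument \cite{Sim}. Let $f,g$ be arbitrary test functions, and choose test
functions $f'\ge|f|$ and $g'\ge|g|$. Let $O_f$ be $\cos\phi(f)$ or
$\sin\phi(f)$. On the lattice, $\phi(f')\pm O_f$ and $\phi(g')\pm O_g$ are
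increasing functions. Adding the four FKG inequalities in pairs and removing
the cutoffs, we find in the limiting measure
\[
|\la O_f;O_g\ra|\le G_\mu(f',g').
\]
Take $f$ supported in $x^0>0$, and let $g$ be the time reflection of $f_T$.
If $\Psi$ is the Hilbert space vector of $O_f-\la O_f\ra$, the bound says that
$(\Psi,\ee^{-TH}\Psi)=O(\ee^{-MT})$. So $\Psi$ lies in the spectral subspace
$H\ge M$. These vectors span the orthogonal complement of $\Omega$. The vacuum
is therefore unique, and $H$ has no spectrum in $(0,M)$. By (\ref{KL}), $M$
itself belongs to the spectrum, so it is the mass gap.

Finally, (\ref{R1}) gives $M\ge\mu-K_0m$ and $M\ge2m$, and hence
$M\ge2\mu/(2+K_0)$. Eqs.(\ref{exact}) and (\ref{R3}) give $M\le\mu+Km$. This
proves (\ref{R4}): the WVR gives the mass gap of the SM with an error at most
linear in the fermion mass, for every value of that mass.

We have not computed $K$, and we have not shown that $M$ is an isolated
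particle mass for all $m/e$. In light-front quantization \cite{Ber} the
squared mass operator is formally the sum of those of a free fermion of mass
$m$ and a free boson of mass $\mu$. This suggests the sharper bound
$M^2\ge\mu^2+4m^2$, which we have not proved.

\begin{thebibliography}{99}
\bibitem{Wit} E.Witten, Nucl.Phys. {\bf B156} (1979) 269.
\bibitem{Ven} G.Veneziano, Nucl.Phys. {\bf B159} (1979) 213.
\bibitem{SS} E.Seiler and I.O.Stamatescu, preprint MPI-PAE/PTh 10/87, 1987.
\bibitem{GS} C.Gattringer and E.Seiler, Ann.Phys. {\bf 233} (1994) 97.
\bibitem{AJW} S.Azakov, H.Joos and A.Wipf, Phys.Lett. {\bf B479} (2000) 245,
hep-th/0002197.
\bibitem{GRTV} L.Giusti, G.C.Rossi, M.Testa and G.Veneziano, Nucl.Phys.
{\bf B628} (2002) 234, hep-lat/0108009.
\bibitem{Sei} E.Seiler, Phys.Lett. {\bf B525} (2002) 355, hep-th/0111125.
\bibitem{Gat} C.Gattringer, Ph.D. thesis, hep-th/9503137.
\bibitem{Adam} C.Adam, Ann.Phys. {\bf 259} (1997) 1, hep-th/9704064.
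\bibitem{FS} J.Fr\"ohlich and E.Seiler, Helv.Phys.Acta {\bf 49} (1976) 889.
\bibitem{GM} M.Gubinelli and S.-J.Meyer, {\it The FBSDE approach to
sine-Gordon up to $6\pi$}, arXiv:2401.13648.
\bibitem{BW} R.Bauerschmidt and C.Webb, {\it The Coleman correspondence at the
free fermion point}, J.Eur.Math.Soc. {\bf 26} (2024) 3137, arXiv:2010.07096.
\bibitem{FP} J.Fr\"ohlich and Y.M.Park, Commun.Math.Phys. {\bf 59} (1978) 235.
\bibitem{Oku} T.Okuda, arXiv:2611.16092.
\bibitem{CJS} S.Coleman, R.Jackiw and L.Susskind, Ann.Phys. {\bf 93} (1975)
267.
\bibitem{Gin} J.Ginibre, Commun.Math.Phys. {\bf 16} (1970) 310.
\bibitem{RSD} O.Regev and N.Stephens-Davidowitz, SIAM J.Discrete Math.
{\bf 31} (2017) 749.
\bibitem{GRS} F.Guerra, L.Rosen and B.Simon, Ann.Math. {\bf 101} (1975) 111.
\bibitem{BK} D.C.Brydges and T.Kennedy, J.Stat.Phys. {\bf 48} (1987) 19.
\bibitem{BB} R.Bauerschmidt and T.Bodineau, Commun.Pure Appl.Math. {\bf 74}
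(2021) 2064.
\bibitem{BH} R.Bauerschmidt and M.Hofstetter, Ann.Probab. {\bf 50} (2022) 455.
\bibitem{GJ} J.Glimm and A.Jaffe, {\it Quantum Physics}, 2nd ed., Springer,
1987, Chapter 6.
\bibitem{DV} P.Di Vecchia and G.Veneziano, Nucl.Phys. {\bf B171} (1980) 253.
\bibitem{LSm} H.Leutwyler and A.Smilga, Phys.Rev. {\bf D46} (1992) 5607.
\bibitem{BMW} R.Bauerschmidt, S.Mason and C.Webb, arXiv:2508.14806.
\bibitem{Sim} B.Simon, Commun.Math.Phys. {\bf 31} (1973) 127.
\bibitem{Ber} H.Bergknoff, Nucl.Phys. {\bf B122} (1977) 215.
\end{thebibliography}
\end{document}
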